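\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}
\title[Subfactors with a given diagonal planar algebra]{The hyperfinite subfactors with a given diagonal planar algebra}
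\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$G$-kernel, planar algebra, subfactor, fundamental group, Borel reducibility}

\begin{abstract}
Bisch, Das and Ghosh described the planar algebra of a diagonal subfactor in terms of finitely many group elements $g_i$ and a $3$-cocycle $\omega$, and showed that each of these planar algebras comes from a hyperfinite subfactor. This subfactor is known to be unique when the elements $g_i^{-1}g_j$ generate an amenable group. We treat all remaining cases, for arbitrary $\omega$. Classifying the hyperfinite subfactors with the given planar algebra is then exactly as hard as classifying all inclusions of separably acting von Neumann algebras, and their relative fundamental groups are precisely the Polishable subgroups of $\R_+$.
\end{abstract}

\maketitle

\section{Introduction}

A subfactor of finite index (\cite{J1}) has a combinatorial invariant, its {\it standard invariant} or {\it planar algebra} (\cite{J2}). By a theorem of Popa, an amenable planar algebra belongs to exactly one hyperfinite subfactor (\cite{P1}, \cite{P2}). Popa asked whether uniqueness always fails for the nonamenable planar algebras of hyperfinite subfactors (\cite[Problem 5.4.7]{P1}). More generally, one would like to know how much information is lost in passing from a hyperfinite subfactor to its planar algebra. We give two exact measures of this loss for every diagonal subfactor with cocycle.

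Let $G$ be a group generated by a finite family $(g_i)_{i\in I}$ and let $\alpha$ be a $G$-kernel on a II$_1$ factor $N$ with $3$-cocycle $\omega$. The associated {\it diagonal subfactor} is the inclusion
\[
N\ni x\longmapsto \sum_{i\in I}E_{i,i}\otimes\alpha_{g_i}(x)\in M_I\otimes N .
\]
Bisch, Das and Ghosh identified its planar algebra with an explicit planar algebra $P=P^{\langle g_i:i\in I\rangle,\omega}$. They deduced from \cite{J3} that every such $P$ is realized by a hyperfinite subfactor, and they proved that all subfactors realizing $P$ are diagonal (\cite[Theorem 4.5, Corollary 4.6, Theorem 4.8]{BDG1}). As they recall, Jones proposed this construction as a possible source of subfactors that cannot be classified. The planar algebra $P$ is amenable if and only if the group
\[
G_0=\langle g_i^{-1}g_j : i,j\in I\rangle
\]
is amenable (\cite{P1}).

For trivial $\omega$ a good deal is known about the nonamenable case. Jones showed that a nonamenable group has at least two outer actions on the hyperfinite II$_1$ factor which are not outer conjugate (\cite{J4}). Continuous families were obtained for property (T) groups in \cite{P3} and were applied to subfactors in \cite{BNP}. The work closest to ours is that of Brothier and Vaes (\cite{BV}). For an arbitrary nonamenable group, they constructed outer actions which remember a given torsion free amenable group. For the group-type subfactors of certain free products $\Z/n*\Z/m$, they encoded conjugacy of ergodic transformations, and they realized as relative fundamental groups the members of a large class of subgroups of $\R_+$ studied in \cite{PV}. Outside the setting of groups, Bisch and Nicoara recently found continua of hyperfinite subfactors with the same Temperley--Lieb--Jones planar algebra (\cite{BN}).

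Our main result (Theorem \ref{main}) holds for {\it every} nonamenable $G_0$ and {\it every} $\omega$. It says first that each orbit equivalence relation of a Borel action of the unitary group $\mathcal U(\ell^2)$ is Borel reducible to isomorphism of hyperfinite subfactors with planar algebra $P$. This is optimal, since isomorphism of arbitrary inclusions of separably acting von Neumann algebras is itself reducible to such a relation. It says secondly that a subgroup of $\R_+$ is the relative fundamental group of a hyperfinite subfactor with planar algebra $P$ if and only if it is {\it Polishable}, that is, it has a Polish group topology finer than the one inherited from $\R_+$. Thus, in both respects, each nonamenable diagonal planar algebra exhibits everything that can occur for subfactors in general.

Both statements come from one construction. Let $H$ be a separable, infinite dimensional real Hilbert space. To each suitably normalized closed set $C\subset\R\oplus H$ we associate a hyperfinite subfactor $\cS(C)$ with planar algebra $P$, in such a way that
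\[
\cS(C_1)\cong\cS(C_2)^t\iff C_2=(t\oplus U)C_1\ \text{ for some } U\in O(H).
\]

The paper is arranged as follows. Section 2 recalls the tools we use. In section 3 we encode $C$ in an infinite measure preserving action of a fixed abelian group, and then in an inclusion $Q\subset L$ of infinite index. The generators of the group are indexed by a tree and labelled by points of $C$. Automorphisms of the tree make the result independent of the labels, while a representation adapted to the tree lets us recover the generators, and the normalization of the measure, from $Q\subset L$. In section 4 we build around this inclusion a $G$-kernel with cocycle $\omega$, and we show that the kernel remembers $Q\subset L$. The plan of recovering a fixed point algebra from a Bernoulli shift is that of \cite{BV}, which rests on Popa's spectral gap rigidity (\cite{P6}). We produce the cocycle by a variant of Jones' construction (\cite{J3}) which is compatible with the Bernoulli structure, and we use an averaging device of Ozawa (\cite{Oz}) in place of a deformation. Section 5 contains the main theorem and an application to irreducible subfactors of index $6$.

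\section{A brief review of kernels, intertwining and Gaussian actions}

All von Neumann algebras have separable predual. We write $\tau$ for a tracial state and $E_Q$ for the trace preserving conditional expectation onto $Q$. Maps between measure spaces are understood modulo null sets.

\subsection*{Kernels and subfactors}
A $G$-{\it kernel} on a II$_1$ factor $N$ is given by automorphisms $\alpha_g$, outer for $g\neq e$, with $\alpha_e=id$ and $\alpha_g\alpha_h=\Ad u(g,h)\circ\alpha_{gh}$. Its cocycle is defined by
\begin{equation}\label{obs}
u(g,h)u(gh,k)=\omega(g,h,k)\,\alpha_g(u(h,k))\,u(g,hk)
\end{equation}
and satisfies
\begin{equation}\label{coc}
\omega(g,h,k)\,\omega(g,hk,l)\,\omega(h,k,l)=\omega(gh,k,l)\,\omega(g,h,kl).
\end{equation}
As in \cite{BDG1}, cocycles are normalized: $\omega=1$ if one of the arguments is $e$.

The amplification $(N\subset M)^t$ is obtained by tensoring with $B(\ell^2)$ and cutting by a projection of trace $t$ in $N\otimes B(\ell^2)$. Two subfactors are {\it stably isomorphic} if one is isomorphic to an amplification of the other. The {\it relative fundamental group} $\cF(N\subset M)$ consists of all $t>0$ with $(N\subset M)^t\cong(N\subset M)$. A family of inclusions acting on a fixed separable Hilbert space is {\it Borel} if it is so for the Effros Borel structure, that is, if the algebras have generating sequences which are Borel functions of the parameter.

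\subsection*{Intertwining}
Let $A,Q$ be unital von Neumann subalgebras of $(M,\tau)$. We write $A\prec_MQ$ if there are a normal, not necessarily unital, $*$-homomorphism $\theta:A\to M_n(Q)$ and a nonzero row $v\in M_{1,n}(M)$ such that $xv=v\theta(x)$ for $x\in A$. By \cite[Theorem 2.1, Corollary 2.3]{P5}, this fails if and only if there are unitaries $u_n\in A$ with
\begin{equation}\label{null}
\|E_Q(xu_ny)\|_2\to0\quad\text{for all }x,y\in M.
\end{equation}
Two Cartan subalgebras $D_1,D_2$ of a II$_1$ factor $M$ with $D_1\prec_MD_2$ are unitarily conjugate (\cite[Theorem A.1]{P4}).

\subsection*{Gaussian actions}
A real Hilbert space has a Gaussian probability space, whose $L^2$-space is the symmetric Fock space. Direct sums of Hilbert spaces correspond to products of probability spaces. A contraction $T$ acts on the Fock space by $\Gamma(T)=\bigoplus_{n\geq0}T^{\otimes n}$. The map $\Gamma$ is multiplicative and weakly continuous, and $\Gamma(0)$ is the projection onto the constants. If $T$ is orthogonal, then $\Gamma(T)$ is induced by a measure preserving transformation.

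\section{An inclusion associated to a closed set}

\subsection*{Closed sets and labellings}
Put $\cV=\R\oplus H$ and
\[
C_*=(\R\times\{0\})\cup\{(0,\xi):\|\xi\|\le1\}.
\]
A closed set $C\subset\cV$ is {\it admissible} if $C=-C$ and the connected component of $0$ in $C$ is $C_*$. Such a set generates $\cV$ as a group.

Let $J$ be the rooted tree of finite sequences of positive integers. We write $i\preceq j$ if $i$ is an initial segment of $j$, and $j^-$ for the parent of $j\ne\emptyset$. A {\it labelling} of an admissible set $C$ is a family $(c_j)_{j\in J}$ in $C$ such that, for every $j$, infinitely many children of $j$ have label $0$, and each nonempty relatively open subset of $C$ contains the labels of infinitely many children of $j$. Every admissible set below is given some labelling.

\subsection*{The action}
The kernel $e^{-\|\xi-\xi'\|^2}$ on $H$ is positive definite, so it is the inner product of a total family of vectors $(k_\xi)_{\xi\in H}$ in a real Hilbert space. Translations and orthogonal maps of $H$ act on this Hilbert space, hence on its Gaussian probability space $Y_0$. The translations act ergodically on $Y_0$, since they tend weakly to $\Gamma(0)$ as $\|\xi\|\to\infty$. Let $Y=\R\times Y_0$, with Lebesgue measure on $\R$. Then $\cV$ acts ergodically on $Y$, and its Koopman representation $\rho$ is strongly continuous. For $t>0$ and $U\in O(H)$, the map $T=t\oplus U$ also acts on $Y$. It multiplies the measure by $t$, and $T(v\cdot y)=(Tv)\cdot(Ty)$.

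The normalization $\eta$ of the vector $e^{-2s^2}\otimes k_0\in L^2(Y)$ satisfies $\langle\rho(v)\eta,\eta\rangle=e^{-\|v\|^2}$. Hence $\rho$ is injective, and
\begin{equation}\label{closed}
\rho(v_n)\text{ converges strongly}\iff v_n\text{ converges in }\cV .
\end{equation}

Let $X=(\Z/2)^J$ with its Haar measure, and let $\Lambda\subset X$ be the subgroup of finitely supported elements, with basis $(e_j)_{j\in J}$. The formula
\[
e_j\cdot(x,y)=\big(x+e_j,\ ((-1)^{x_j}c_j)\cdot y\big)
\]
defines commuting involutions, hence a free measure preserving action of $\Lambda$ on $Z=X\times Y$.

Let $\mathsf u$ be the Koopman representation of this action and let $s_j$ be multiplication by $(-1)^{x_j}$. The operators $T_j^{\pm}=(1\mp s_j)\mathsf u(e_j)$ have the form $t_j^\pm\otimes\rho(\pm c_j)$. Here $\|t_j^\pm\|=2$, and $\langle t_j^\pm f,f'\rangle=\langle f,f'\rangle$ when $f,f'\in L^2(X)$ do not depend on $x_j$. Therefore, as $j$ leaves the finite subsets of $J$,
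\begin{equation}\label{weak}
T_j^\pm-1\otimes\rho(\pm c_j)\longrightarrow0\quad\text{weakly.}
\end{equation}
In particular, an invariant function in $L^\infty(Z)$ commutes with $1\otimes\rho(C)$, hence with $1\otimes\rho(\cV)$. It thus lies in $L^\infty(X)$ and is constant. So the action is ergodic.

When two admissible sets $C_1,C_2$ are given, we attach the subscripts $1,2$ to the objects built from them, and denote the labels by $c_j$ and $c'_j$. A permutation $\delta$ of $J$ acts on $X$ and $\Lambda$, with $\delta(e_j)=e_{\delta(j)}$. A {\it $\delta$-conjugacy of modulus $t$} is an isomorphism $\varphi:Z_1\to Z_2$ which multiplies the measure by $t$ and satisfies $\varphi(\lambda z)=\delta(\lambda)\varphi(z)$.

\begin{lemma}\label{conj}
{\rm(i)} If $C_2=(t\oplus U)C_1$ with $t>0$ and $U\in O(H)$, then there is a $\delta$-conjugacy of modulus $t$ for some automorphism $\delta$ of the rooted tree $J$.

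{\rm(ii)} If there is a $\delta$-conjugacy of modulus $t$ for some permutation $\delta$ of $J$, then $C_2=(t\oplus U)C_1$ for some $U\in O(H)$.
\end{lemma}

\pf (i) Put $T=t\oplus U$ and fix positive numbers $\varepsilon_j$, $j\in J$, with finite sum. We define $\delta$ level by level. Once $\delta(j)$ is known, match the children of $j$ with those of $\delta(j)$ by going back and forth, so that the $n$-th matched pair $(i,\delta(i))$ satisfies $\|c'_{\delta(i)}-Tc_i\|<2^{-n}\varepsilon_j$. This is possible by the definition of a labelling. Regarding $x_j$ as $0$ or $1$, we obtain a continuous map
\[
b:X\to\cV,\qquad b(x)=\sum_{j\in J}x_j\,(c'_{\delta(j)}-Tc_j).
\]
Since $b(x+e_j)-b(x)=(-1)^{x_j}(c'_{\delta(j)}-Tc_j)$, the skew product $\varphi(x,y)=(\delta(x),b(x)\cdot Ty)$ is a $\delta$-conjugacy of modulus $t$.

(ii) Let $\Phi:L^2(Z_1)\to L^2(Z_2)$ be the unitary induced by the conjugacy $\varphi$. The function $(s_j\circ\varphi^{-1})s_{\delta(j)}$ is $\Lambda$-invariant, hence constant. So $\Phi T_j^+\Phi^*$ is one of the two operators $T^\pm_{\delta(j)}$. Given $c\in C_1$, choose distinct $j_n$ with $c_{j_n}\to c$. By (\ref{weak}), with suitable signs,
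\[
1\otimes\rho(\pm c'_{\delta(j_n)})\longrightarrow\Phi(1\otimes\rho(c))\Phi^*\quad\text{weakly.}
\]
The limit is unitary, so the convergence is strong, and by (\ref{closed}) the limit lies in $1\otimes\rho(C_2)$. By symmetry, $\Ad\Phi$ maps $1\otimes\rho(C_1)$ onto $1\otimes\rho(C_2)$. It therefore induces a bicontinuous additive bijection $T$ of $\cV$ with $TC_1=C_2$. Such a map is linear and preserves $C_*$. It must preserve the only line contained in $C_*$, and then also the unit ball of $H$. Thus $T=a\oplus U$ with $a\ne0$ and $U\in O(H)$.

Now $\varphi$ conjugates translation by $1$ in the coordinate $\R$ to translation by $a$. Fundamental domains for these two transformations have measure $1$ and $|a|$ respectively, so $|a|=t$. Since $C_1=-C_1$, we may replace $T$ by $-T$ if $a<0$. \qed

\subsection*{A representation adapted to the tree}
Let $(\epsilon_j)_{j\in J}$ be independent random signs with mean $\frac12$, and let $H_\pi$ be the real $L^2$-space of their joint distribution. Let $\pi(e_j)$ be multiplication by $\prod_{i\preceq j}\epsilon_i$. The elements $f_\emptyset=e_\emptyset$ and $f_j=e_j+e_{j^-}$ form a second basis of $\Lambda$, and $\pi(f_j)=\epsilon_j$.

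Fix a countably infinite group $G$. Let $\cA$ be the $L^\infty$-algebra of the Gaussian space of
\[
\ell^2_\R(G)\otimes\big(H_\pi\oplus\ell^2_\R(\Lambda)\big).
\]
The group $\Lambda$ acts on $\cA$ through the sum of $\pi$ and the regular representation, and $G$ acts through left translation on $\ell^2_\R(G)$. Denote by $W$ the representation of $\Lambda$ on $L^2(\cA)$, and put $\Theta=\Gamma(1\otimes(\frac12\oplus0))$. This positive operator commutes with $W(\Lambda)$, and its eigenvalues are $0$ and $2^{-n}$, $n\ge0$.

\begin{lemma}\label{limits}
{\rm(i)} If $j_n$ are distinct children of $j$, then $W(e_{j_n})\to\Theta W(e_j)$ and $W(e_{j_1}+\dots+e_{j_n})\to\Gamma(0)$ weakly.

{\rm(ii)} Suppose that $\lambda_n\in\Lambda\setminus\{0\}$ tends to $0$ in $X$, that $W(\lambda_n)\to T$ weakly, and that $\frac12$ is an eigenvalue of $|T|$. Then $T=\Theta W(\mu)$ with $\mu\in\{0\}\cup\{e_j:j\in J\}$.
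\end{lemma}

\pf Consider distinct elements $\lambda_n=\sum_{j\in F_n}f_j$ of $\Lambda$. In the regular representation they tend weakly to $0$. Testing $\pi(\lambda_n)$ against functions of finitely many $\epsilon_j$ gives two facts. If $|F_n|\to\infty$, then $W(\lambda_n)\to\Gamma(0)$. If $F_n=F\sqcup F_n'$, where $|F'_n|=k\geq 1$ and $F'_n$ is eventually disjoint from each finite set, then $W(\lambda_n)\to\Theta^kW(\mu)$ with $\mu=\sum_{j\in F}f_j$. This proves (i).

In (ii), one of these two cases holds along a subsequence. The assumption on $|T|$ leaves only the second, with $k=1$. So $\lambda_n=\mu+e_{j_n}+e_{j_n^-}$, where $e_{j_n}\to0$ in $X$. Hence $\mu=\lim e_{j_n^-}$ belongs to the closed set $\{0\}\cup\{e_j:j\in J\}$. \qed

\subsection*{The inclusion}
Put
\[
\cQ=L^\infty(Z)\rtimes\Lambda\ \subset\ \mathcal L=(\cA\otimes L^\infty(Z))\rtimes\Lambda .
\]
The algebra $\cQ$ is a II$_\infty$ factor. For $s>0$ let $p^s$ be the indicator function of $Z^s=X\times[0,s]\times Y_0$, and set $Q^s=p^s\cQ p^s$ and $L^s=p^s\mathcal Lp^s$.

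\begin{lemma}\label{incl}
If there is a $\tau$-preserving isomorphism of $Q_1^1\subset L_1^1$ onto $Q_2^t\subset L_2^t$, then $C_2=(t\oplus U)C_1$ for some $U\in O(H)$.
\end{lemma}

\pf Identify both inclusions with $Q\subset L$. Then $Q$ has the two Cartan subalgebras $D_1=L^\infty(Z_1^1)$ and $D_2=L^\infty(Z_2^t)$, and $D_i'\cap L=\cA_i\otimes D_i$ by freeness.

\medskip
\noindent{\it Matching the Cartan subalgebras:}
The signs of the Gaussian variables of one copy of the basis of $\ell^2_\R(\Lambda)$ form an orthonormal family $(a_\lambda)_{\lambda\in\Lambda}$ in $\cA_2$, which $\Lambda$ permutes by translation. If $x=\sum x_\nu u_\nu\in Q$ is expanded in the second crossed product, then $xa_\mu=\sum_\nu a_{\mu+\nu}x_\nu u_\nu$. So $\cK=\bigoplus_\lambda a_\lambda L^2(Q)$ is a nonzero $Q$-subbimodule of $L^2(L)$.

Suppose that $D_1\not\prec_QD_2$. By (\ref{null}) there are unitaries $d_n\in D_1$ each of whose Fourier coefficients tends to $0$ in $\|\cdot\|_2$. Then $\|E_Q(a_\lambda d_na_\mu)\|_2\to0$ for all $\lambda,\mu$. Hence $\langle d_n\xi d_n^*,\xi'\rangle\to0$ for $\xi,\xi'\in\cK$, and $\cK$ has no nonzero $D_1$-central vector. The projection onto $\cK$ is $Q$-bimodular, so it annihilates $\cA_1$, and then the total set $\cA_1Q$. This is absurd. After a unitary conjugation in $Q$, we may thus assume that $D_1=D_2$.

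The isomorphism now induces an orbit equivalence $\varphi:Z_1^1\to Z_2^t$ which multiplies the measure by $t$. Write $\varphi(\lambda z)=\kappa(\lambda,z)\varphi(z)$ for $z,\lambda z\in Z_1^1$. Disintegrating the isomorphism $\cA_1\otimes D_1\to\cA_2\otimes D_2$ over $\varphi$ gives a measurable field of unitaries $\Psi_z$ on $L^2(\cA)$. The image of $p^1u_\lambda p^1$ is a partial isometry of $Q$ which normalizes $D_2$ and implements $\varphi(z)\mapsto\varphi(\lambda z)$. Consequently
\begin{equation}\label{field}
\Psi_{\lambda z}\,W(\lambda)\,\Psi_z^*=W(\kappa(\lambda,z))\qquad(z,\lambda z\in Z_1^1).
\end{equation}

\medskip
\noindent{\it Finding the permutation:}
Fix $j$ and choose distinct children $j_n$ of $j$ with $c_{j_n}=0$. The $e_{j_n}$ preserve $Z_1^1$ and change only the coordinate $x_{j_n}$. So $f(e_{j_n}z)\to f(z)$ in measure for every measurable map $f$ from $Z_1^1$ to a Polish space. Apply this to $\Psi$ and to the $X$-coordinate of $\varphi$. Along a subsequence, and for almost every $z$, we get that $\Psi_{e_{j_n}z}\to\Psi_z$ strongly and that the nonzero elements $\kappa(e_{j_n},z)$ tend to $0$ in $X$. By (\ref{field}) and Lemma \ref{limits},
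\[
\Psi_z\Theta W(e_j)\Psi_z^*=\Theta W(\mu)\quad\text{for some }\mu\in\{0\}\cup\{e_i:i\in J\}.
\]
Taking absolute values shows that $\Psi_z$ commutes with $\Theta$.

From now on we restrict all operators to $(\ker\Theta)^\perp$, where we obtain $\Psi_zW(e_j)\Psi_z^*=W(\mu)$. The constant function $1$ in a copy of $H_\pi$ gives a unit vector $\xi$ in this space with $\langle W(\nu)\xi,\xi\rangle\le\frac12$ for $\nu\neq0$. Hence
\begin{equation}\label{discrete}
\|W(\nu)\xi-\xi\|\geq1\qquad(\nu\in\Lambda\setminus\{0\}).
\end{equation}
In particular $W$ remains faithful, and $\mu\ne0$. The same reasoning applies to the inverse isomorphism. So there is a permutation $\delta_z$ of $J$ with $\Psi_zW(\lambda)\Psi_z^*=W(\delta_z(\lambda))$ for all $\lambda$. Since $\Lambda$ is abelian, (\ref{field}) gives $\delta_{\lambda z}=\delta_z$. By ergodicity, $\delta_z$ is a constant $\delta$.

\medskip
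\noindent{\it Constructing the conjugacy:}
Equation (\ref{field}) now reads $\Psi_{\lambda z}\Psi_z^*=W(\kappa(\lambda,z)-\delta(\lambda))$. Choose a set $Z_0\subset Z_1^1$ of positive measure on which $\|\Psi_z^*\xi-\Psi_{z'}^*\xi\|<1$. By (\ref{discrete}), $\kappa(\lambda,z)=\delta(\lambda)$ whenever $z,\lambda z\in Z_0$. The map
\[
\lambda z\longmapsto\delta(\lambda)\varphi(z)\qquad(z\in Z_0,\ \lambda\in\Lambda)
\]
is therefore well defined. It is injective, because $\varphi$ is an orbit equivalence and the actions are free. By ergodicity its domain and range are conull in $Z_1$ and $Z_2$. It is a $\delta$-conjugacy of modulus $t$, and Lemma \ref{conj}(ii) applies. \qed

\section{Kernels with a prescribed cocycle}\label{kernels}

In this section $G$ is a countable group, $G_0$ is a nonamenable subgroup and $\omega$ is a normalized $3$-cocycle of $G$.

\subsection*{The factor}
Let $\mathcal E$ be the set of ordered pairs $[g,h]$ of distinct elements of $G$, thought of as edges. Let $\wt K$ be the free abelian group on $\mathcal E$, and put $[g,g]=0$. Let $K\subset\wt K$ be the group of cycles, that is, the kernel of the map $[g,h]\mapsto h-g\in\Z[G]$. The group $G$ acts on $\mathcal E$, $\wt K$ and $K$ by left translation.

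Let $\cA_0=L^\infty(\{0,1\}^{\mathcal E\times\Z\times\Lambda})$ with the uniform product measure. We let $G$ act through the first coordinate of $\mathcal E\times\Z\times\Lambda$ and $\Lambda$ through the third. A generator $a\in\mathcal E$ of $\wt K$ shifts the second coordinate on $\{a\}\times\Z\times\Lambda$ and fixes all other indices. We let $\wt K$ act trivially on $\cA$ and on $Z$. For an admissible set $C$, define
\[
\cR=(\cA_0\otimes\cA\otimes L^\infty(Z))\rtimes(K\times\Lambda)\ \subset\
\wt\cR=(\cA_0\otimes\cA\otimes L^\infty(Z))\rtimes(\wt K\times\Lambda),
\]
and put $R^s=p^s\cR p^s$ and $\wt R^s=p^s\wt\cR p^s$. The canonical unitaries $w_a$, $a\in\wt K$, commute with $\mathcal L$. We write $LK$ for the abelian algebra generated by the $w_k$, $k\in K$. Subalgebras of $(\cA_0\otimes\cA)\rtimes\wt K$ commute with $p^s$, and we identify them with their reductions by $p^s$.

Each edge $[g,h]$ occurs in the cycle $[g,h]+[h,g]$. So all $K$-orbits in $\mathcal E\times\Z\times\Lambda$ are infinite, and $K$ acts ergodically on $\cA_0$. Comparing Fourier coefficients, we get
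\begin{equation}\label{comm}
(LK)'\cap R^s=LK\otimes L^s .
\end{equation}

\begin{lemma}\label{mixing}
Let $\theta:Q^s\to M_n(Q^s)$ be a $*$-homomorphism and let $v\in M_{1,n}(R^s)$ satisfy $xv=v\theta(x)$ for $x\in Q^s$. Then the entries of $v$ lie in $LK\otimes Q^s$. In particular, $(Q^s)'\cap R^s=LK$.
\end{lemma}

\pf Put $N=LK\otimes Q^s$. Choose distinct children $j_m$ of the root with label $0$, and let $\lambda_m=e_{j_1}+\dots+e_{j_m}$. Then $y_m=p^su_{\lambda_m}$ is a unitary of $Q^s$. By Lemma \ref{limits}(i), and because Bernoulli shifts are mixing,
\[
E_N(a^*y_mb)=\tau(a^*\lambda_m(b))\,y_m\to0
\]
for $a,b\in\cA_0\otimes\cA$ of trace zero. The spaces $aN$, for such $a$, span $L^2(R^s)\ominus L^2(N)$. Hence $\|E_N(x^*y_mx')\|_2\to0$ for all $x,x'\in R^s\ominus N$. The row $v_0=v-E_N(v)$ satisfies the same relation as $v$, so
\[
\|E_N(v_0^*v_0)\|_2=\|E_N(v_0^*v_0)\theta(y_m)\|_2=\|E_N(v_0^*y_mv_0)\|_2\to0 .
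\]
Thus $v_0=0$. \qed

\medskip
It follows that $L^s$ is a factor. So is $R^s$, since $K$ acts faithfully on $\cA_0$. As $K\times\Lambda$ is abelian, $R^s$ is the hyperfinite II$_1$ factor (\cite{Co}).

\subsection*{The automorphisms}
For $g\in G$ define a character of $\wt K$ by
\[
\chi_g([x,y])=\ol\omega(g,x,x^{-1}y).
\]
Let $\gamma_g$ be the automorphism of $\wt\cR$ which acts on $\cA_0\otimes\cA$ by the given action of $g$, fixes $\cQ$ pointwise, and sends $w_a$ to $\chi_g(a)w_{ga}$. Put
\[
\alpha_g=\Ad w_{[e,g]}\circ\gamma_g .
\]
These automorphisms preserve the trace, leave $\cR$ invariant and fix $\cQ$ pointwise. In particular they restrict to $R^s$ and $\wt R^s$.

\begin{lemma}\label{kernel}
The automorphisms $\alpha_g$ form a $G$-kernel on $R^s$ with cocycle $\omega$. They preserve $LK$, and the only elements of $LK$ fixed by all $\alpha_g$, $g\in G_0$, are the scalars.
\end{lemma}

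\pf Identity (\ref{coc}) for $(g,h,x,x^{-1}y)$ gives
\[
\chi_h([x,y])\,\chi_g([hx,hy])\,\ol{\chi_{gh}([x,y])}=\omega(g,h,x)\,\ol\omega(g,h,y).
\]
The character of $\wt K$ defined by the right-hand side is trivial on cycles. Hence $\gamma_g\gamma_h=\gamma_{gh}$ on $\cR$, and there $\alpha_g\alpha_h=\Ad u(g,h)\circ\alpha_{gh}$ with
\[
u(g,h)=w_{z(g,h)},\qquad z(g,h)=[e,g]+[g,gh]-[e,gh]\in K .
\]
We have $z(g,h)+z(gh,k)=g\,z(h,k)+z(g,hk)$, and $\chi_g(z(h,k))=\ol\omega(g,h,k)$ because $\omega$ is normalized. This gives (\ref{obs}).

A unitary of $R^s$ implementing $\alpha_g$ lies in $(Q^s)'\cap R^s=LK$. It therefore commutes with $\cA$, which forces $g=e$. Finally, $\alpha_g(w_k)$ is a multiple of $w_{gk}$, and a nonzero $k\in K$ has finite stabilizer. Since $G_0$ is infinite, the last assertion follows. \qed

\medskip
The next lemma is the only place where the nonamenability of $G_0$ is needed.

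\begin{lemma}\label{solid}
Let $A\subset R^s$ be a unital von Neumann subalgebra. Suppose that for each $g\in G_0$ there is a unitary $V_g\in R^s$ such that $\beta_g=\Ad V_g\circ\alpha_g$ fixes $A$ pointwise. Then $A\prec_{R^s}Q^s$.
\end{lemma}

\pf Write $Q=Q^s$, and suppose that unitaries $u_n\in A$ satisfy (\ref{null}) for all $x,y\in R^s$. For $a,b\in\wt K$ we have $E_Q(w_axu_nyw_b)=E_Q(w_{a+b}xu_ny)$, which vanishes unless $a+b\in K$. So (\ref{null}) holds for all $x,y\in\wt R^s$, and we work in this larger algebra.

For $g\in G$, let $B_g$ be generated by the $g$-th tensor factor of $\cA$, the coordinates of $\cA_0$ over the edges $[g,h]$, $h\ne g$, and the unitaries $w_{[g,h]}$. Then
\[
(\cA_0\otimes\cA)\rtimes\wt K=\bigotimes_{g\in G}B_g ,\qquad \alpha_g(B_h)=B_{gh},
\]
and $\Lambda$ preserves each $B_g$. For $F\subset G$ put $B_F=\bigotimes_{g\in F}B_g$. The closed span $M(F)$ of $B_FQ$ is a von Neumann subalgebra of $\wt R^s$, and $E_{M(G\setminus F)}$ agrees with $E_Q$ on $M(F)$. For finite $F$, let $\cH_F$ be the closed span of $\big(\bigotimes_{g\in F}(B_g\ominus\C)\big)Q$ in $L^2(\wt R^s)$, and let $P_F$ be the projection onto it. The space $L^2(\wt R^s)$ is the orthogonal sum of the $Q$-bimodules $\cH_F$, and $\alpha_g(\cH_F)=\cH_{gF}$.

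\medskip
\noindent{\it The $u_n$ leave every $\cH_F$:}
Fix a finite set $F$ and put $x_n=E_{M(F)}(u_n)$. Let $g,h\in G_0$ with $gF\cap hF=\emptyset$. We claim that
\begin{equation}\label{orth}
\tau\big(\alpha_g(x_n)^*\,x\,\alpha_h(x_n)\,x'\big)\to0\qquad(x,x'\in\wt R^s).
\end{equation}
By density we may take $x=bm$ and $x'=m'b'$, with $b,b'\in B_{gF}$ and $m,m'\in M(G\setminus gF)$. The trace then equals $\tau\big(E_Q(b'\alpha_g(x_n)^*b)\,m\alpha_h(x_n)m'\big)$. Moreover
\[
E_Q(b'\alpha_g(x_n)^*b)=E_Q\big(\alpha_g^{-1}(b')\,u_n^*\,\alpha_g^{-1}(b)\big)\to0
\]
in $\|\cdot\|_2$, which proves (\ref{orth}).

In particular $\langle\beta_h(x_n),\beta_g(x_n)\rangle\to0$. Choose $h_1,\dots,h_l\in G_0$ such that the sets $h_iF$ are disjoint. Since $\beta_{h_i}(u_n)=u_n$,
\[
l\,\|x_n\|_2^2=\Big\langle\sum_i\beta_{h_i}(x_n),u_n\Big\rangle\le\big(l\,\|x_n\|_2^2+o(1)\big)^{1/2}.
\]
As $l$ is arbitrary, $\|x_n\|_2\to0$. Thus $P_Fu_n\to0$ for every finite $F$.

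\medskip
\noindent{\it An invariant mean:}
Let $\ell$ be a proper length function on $G$. Following \cite{Oz}, for finite nonempty $F$ let $\zeta_F$ be the probability measure on $G$ proportional to the function $(|F|+\ell)1_F$. The $\ell^1$-norm of this function, divided by $|F|$, tends to infinity as $F\to\infty$ in the countable set of finite subsets of $G$. The function changes by $O(|F|)$ in $\ell^1$ if $F$ is altered inside a fixed finite set $F_0$. Its translate by $g$ differs from the function of $gF$ by at most $\ell(g)|F|$. Therefore
\begin{equation}\label{zeta}
\max_{F'\triangle F\subset F_0}\|\zeta_{F'}-\zeta_F\|_1\to0,\qquad\|\zeta_{gF}-g\zeta_F\|_1\to0\qquad(F\to\infty).
\end{equation}
For $f\in\ell^\infty(G)$ put $T_f=\sum_{F\ne\emptyset}\zeta_F(f)P_F$. With limits taken along a free ultrafilter, $\mathfrak m(f)=\lim\langle T_fu_n,u_n\rangle$ is a mean on $G$.

Let $(y_n)$ be any sequence of unitaries with $P_Fy_n\to0$ for all $F$, and let $x\in M(F_0)$ with $F_0$ finite. Left and right multiplication by $x$ preserve each block $\bigoplus_{F'\subset F_0}\cH_{F\cup F'}$, where $F\cap F_0=\emptyset$. By (\ref{zeta}), $T_f$ is within $o(1)$ of a scalar on this block as $F\to\infty$. Hence
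\[
\lim\langle T_f(xy_n),xy_n\rangle=\lim\langle T_fy_n,x^*xy_n\rangle,
\]
and similarly for right multiplication. Take $x=E_{M(F_0)}(V)$ for a unitary $V$, and let $F_0$ increase to $G$. We find that $\lim\langle T_fy_n,y_n\rangle$ is unchanged when $y_n$ is replaced by $Vy_n$ or $y_nV$. Since $u_nV_g=V_g\alpha_g(u_n)$, we get for $g\in G_0$
\[
\mathfrak m(f)=\lim\langle T_f\alpha_g(u_n),\alpha_g(u_n)\rangle=\lim\sum_{F\neq\emptyset}\zeta_{gF}(f)\|P_Fu_n\|_2^2=\mathfrak m(f(g\,\cdot)),
\]
using (\ref{zeta}) once more. But $G_0$ is nonamenable and acts freely on $G$, so it preserves no mean on $G$. \qed

\begin{lemma}\label{fixed}
Let $\psi:R_1^1\to R_2^t$ be an isomorphism which carries the image of $G_0$ in $\Out R_1^1$ onto the image of $G_0$ in $\Out R_2^t$. Then $\psi(Q_1^1)$ is unitarily conjugate to $Q_2^t$.
\end{lemma}

\pf Identify both factors with $R$. Write $Q_1,Q_2$ for $Q_1^1,Q_2^t$, write $\alpha^1,\alpha^2$ for the two kernels, and let $A_i=Q_i'\cap R$ be the two copies of $LK$. There are a bijection $g\mapsto g'$ of $G_0$ and unitaries $V_g$ with $\alpha^1_{g'}=\Ad V_g\circ\alpha^2_g$. Lemma \ref{solid}, used in both directions, gives normal homomorphisms $\theta:Q_1\to M_n(Q_2)$ and $\vartheta:Q_2\to M_m(Q_1)$ and nonzero rows $v,w$ over $R$ with
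\[
xv=v\theta(x)\quad(x\in Q_1),\qquad yw=w\vartheta(y)\quad(y\in Q_2).
\]
Cutting down $\theta$, we may assume that $\theta(1)$ is the support of $E_{M_n(Q_2)}(v^*v)$. Then $vq\ne0$ for every nonzero projection $q\le\theta(1)$ of $M_n(Q_2)$.

\medskip
\noindent{\it Reduction to finite index:}
The row $\alpha_g^2(w)V_g^*$ satisfies the same relation as $w$. Since $ww^*\in A_2$, Lemma \ref{kernel} shows that the left supports of these rows have supremum $1$. So we may assume that $z=v(1_n\otimes w)$ is nonzero. We have $xz=z\sigma(x)$ for $x\in Q_1$, where $\sigma=(id\otimes\vartheta)\circ\theta$. By Lemma \ref{mixing}, the entries of $z$ lie in $A_1\otimes Q_1$. Applying a suitable normal functional of $A_1$, we get a nonzero row $z_0$ over $Q_1$ with $xz_0=z_0\sigma(x)$. The element $z_0z_0^*$ is a scalar, which we normalize to be $1$.

Consider the II$_1$ factors
\[
N_0=\sigma(Q_1)\ \subset\ N_1=(id\otimes\vartheta)\big(\theta(1)M_n(Q_2)\theta(1)\big)\ \subset\ N_2=\sigma(1)M_{nm}(Q_1)\sigma(1).
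\]
The projection $f=z_0^*z_0$ commutes with $N_0$, and $fN_2f=N_0f$. So $L^2(N_2)f$ has finite dimension as a right $N_0$-module. Let $q\in N_0'\cap N_1$ be a nonzero spectral projection of $E_{N_1}(f)$ for an interval $[\varepsilon,1]$, $\varepsilon>0$. The map $y\mapsto yf$ from $L^2(N_1)q$ to $L^2(N_2)f$ is right $N_0$-linear and bounded below. Hence $N_0q\subset qN_1q$ has finite index. Choose a minimal projection in the relative commutant of this inclusion, pull it back by $id\otimes\vartheta$, and use it to cut down $\theta$ and $v$. We may thus assume that $v\neq0$ and that
\[
\theta(Q_1)\subset\widehat Q=\theta(1)M_n(Q_2)\theta(1)
\]
is irreducible of finite index. Let $(m_j)$ be a Pimsner--Popa basis for this inclusion, so that $y=\sum_jm_jE_{\theta(Q_1)}(m_j^*y)$ for $y\in\widehat Q$.

Put $\widehat R=\theta(1)M_n(R)\theta(1)$. The inclusion $\widehat Q\subset\widehat R$ is isomorphic to some $Q_2^s\subset R_2^s$. If $x\in\theta(Q_1)'\cap\widehat R$, then the row $(m_jx)_j$ satisfies the hypothesis of Lemma \ref{mixing} for the homomorphism $y\mapsto(E_{\theta(Q_1)}(m_i^*ym_j))_{i,j}$. So $x=\sum_jm_jxE_{\theta(Q_1)}(m_j^*)$ lies in $A_2\otimes\widehat Q$. By irreducibility,
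\[
\theta(Q_1)'\cap\widehat R=A_2\,\theta(1).
\]

\medskip
\noindent{\it Finding a unitary:}
Let $\cX$ be the space of all rows $r\in M_{1,n}(R)$ with $xr=r\theta(x)$ for $x\in Q_1$. Then $\cX\cX^*\subset A_1$ and $\cX^*\cX\subset A_2\theta(1)$, and both algebras are abelian. Take now for $v$ a maximal partial isometry in $\cX$, so that $(1-vv^*)\cX(\theta(1)-v^*v)=0$. For $r\in\cX$ we also have
\[
(1-vv^*)rv^*=rv^*(1-vv^*)=0 .
\]
Hence $(1-vv^*)\cX=0$, and in the same way $\cX(\theta(1)-v^*v)=0$. So $vv^*$ and $v^*v$ are the left and right supports of $\cX$. The maps $r\mapsto V_g\alpha_g^2(r)$, $g\in G_0$, are bijections of $\cX$. Thus $vv^*$ is fixed by all $\alpha^1_{g'}$ and $v^*v$ by all $\alpha^2_g$. Lemma \ref{kernel} gives $vv^*=1$ and $v^*v=\theta(1)$.

In particular $\theta(1)$ is equivalent to $E_{1,1}\otimes1$ in $M_n(Q_2)$. So we may take $n=1$, with $v$ unitary and $\theta=\Ad v^*$. Then $v^*A_1v=A_2$. Lemma \ref{mixing}, applied to $Q_1$ and the row $(vm_jv^*)_j$, gives
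\[
Q_2\subset v^*(A_1\otimes Q_1)v=A_2\otimes\theta(Q_1).
\]
Therefore $\theta(Q_1)=Q_2$. \qed

\begin{theorem}\label{class}
Let $C_1,C_2$ be admissible sets with arbitrary labellings, and let $t>0$. The following are equivalent.

{\rm(i)} $C_2=(t\oplus U)C_1$ for some $U\in O(H)$.

{\rm(ii)} Some isomorphism $R_1^1\to R_2^t$ intertwines the automorphisms $\alpha_g$ for all $g\in G$.

{\rm(iii)} Some isomorphism $R_1^1\to R_2^t$ carries the image of $G_0$ in $\Out R_1^1$ onto its image in $\Out R_2^t$.
\end{theorem}

\pf Assume (i), and take $\delta$ and $\varphi$ from Lemma \ref{conj}(i). Let $\delta$ act on $H_\pi$ by permuting the $\epsilon_j$, on $\ell^2_\R(\Lambda)$ by permuting the basis, and on $\mathcal E\times\Z\times\Lambda$ through the last coordinate. This gives an automorphism of $\cA_0\otimes\cA$ which commutes with $G$ and $\wt K$. Since $\delta$ preserves $\preceq$, it conjugates the action of $\lambda$ to that of $\delta(\lambda)$. Together with $\varphi$ it defines an isomorphism $\wt\cR_1\to\wt\cR_2$ which fixes each $w_a$, intertwines each $\alpha_g$, maps $\cR_1,\cQ_1$ onto $\cR_2,\cQ_2$, and multiplies the trace by $t$. After conjugation by a unitary of $\cQ_2$ it sends $p^1$ to $p^t$. This proves (ii), which clearly implies (iii).

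Assume (iii). By Lemma \ref{fixed} there is an isomorphism $R_1^1\to R_2^t$ mapping $Q_1^1$ onto $Q_2^t$. It preserves $LK$ by Lemma \ref{mixing}, so by (\ref{comm}) it maps $LK\otimes L_1^1$ onto $LK\otimes L_2^t$. Disintegrate it over the center $LK$. Almost every fibre is an isomorphism of the factors $L_1^1$ and $L_2^t$ which maps $Q_1^1$ onto $Q_2^t$. Lemma \ref{incl} gives (i). \qed

\begin{remark}\label{action}
If $\omega=1$, then $\gamma$ is an action of $G$. The factor $\Ad w_{[e,g]}$ in $\alpha_g$ was used only to produce the cocycle. So $\gamma$ is an outer action on $R^s$, and Theorem \ref{class} holds for $\gamma$ with the same proof.
\end{remark}

\section{The hyperfinite subfactors of a diagonal planar algebra}

We need two facts about admissible sets. The first uses the observation of Gao and Pestov (\cite{GP}) that an abelian Polish group is a quotient of a closed subgroup of $\ell^1$. We include the short argument.

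\begin{lemma}\label{polish}
For every Polishable subgroup $\cF\subset\R_+$ there is an admissible set $C$ with
\[
\cF=\{t>0:(t\oplus U)C=C\text{ for some }U\in O(H)\}.
\]
\end{lemma}

\pf Let $d$ be a complete invariant metric for the Polish topology of $\cF$. Let $(t_n)$ list a countable dense subset of $\cF$, each element infinitely often. Put
\[
\Sigma=\Big\{k\in\Z^{\mathbb N}:\|k\|=\sum_n\big(d(t_n,1)+2^{-n}\big)|k_n|<\infty\Big\}.
\]
This is a complete separable metric group, and $q(k)=\prod_nt_n^{k_n}$ defines a continuous homomorphism $\Sigma\to\cF$. It is onto. Indeed, given $t\in\cF$, choose $n_1<n_2<\cdots$ with $d(t,t_{n_1}\cdots t_{n_l})<2^{-l}$. The indicator function of $\{n_1,n_2,\dots\}$ then belongs to $\Sigma$ and is mapped to $t$.

The function $e^{-\|k\|}$ is positive definite on $\Sigma$. So there are an orthogonal representation $k\mapsto U_k$ on $H$ and a vector $\xi$ of norm $2$ with $\langle U_k\xi,\xi\rangle=4e^{-\|k\|}$. If $U_{k^{(n)}}\xi$ converges, then $(k^{(n)})$ is a Cauchy sequence. Hence $S=\{(q(k),U_k\xi):k\in\Sigma\}$ is closed, and $C=C_*\cup S\cup(-S)$ is admissible. Each $q(k)\oplus U_k$ preserves $C$. Conversely, if $t\oplus U$ preserves $C$, then $(t,U\xi)\in S$, and so $t\in\cF$. \qed

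\begin{lemma}\label{univ}
Let $\mathcal U(\ell^2)$ act in a Borel way on a standard Borel space $\Omega$. There are admissible sets $C_x$, $x\in\Omega$, with labellings that are Borel functions of $x$, such that $C_y=(t\oplus U)C_x$ for some $U\in O(H)$ if and only if $t=1$ and $x,y$ are in the same orbit.
\end{lemma}

\pf The group $\mathcal U(\ell^2)$ is a closed subgroup of the orthogonal group $O$ of the underlying real Hilbert space $H_0$. By \cite[Theorems 2.3.5 and 2.6.1]{BK}, the orbit relation of a Borel action of a closed subgroup of $O$ is Borel reducible to that of left translation on the sequences $(F_k)_{k\ge1}$ of closed subsets of $O$. So it suffices to treat the latter action.

Write $H=H_0\otimes\ell^2_\R$, and fix orthonormal bases $(b_m)_{m\geq1}$ of $H_0$ and $(h_m)_{m\geq1}$ of $\ell^2_\R$. The map $\iota(u)=\sum_m2^{-m}ub_m\otimes h_m$ is a homeomorphism of $O$ onto a subset of a sphere in $H$, and $\iota(u'u)=(u'\otimes1)\iota(u)$. Let $S_{2k}$ be the closure of $\iota(F_k)$, so that $F_k=\iota^{-1}(S_{2k})$. Let $S_1,S_3,S_5,\dots$ list the unit spheres of the subspaces $H_0\otimes h_m$ and $H_0\otimes(h_1+h_m)$. An orthogonal map preserves each of these spheres if and only if it has the form $u\otimes1$. The set
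\[
C=C_*\cup\bigcup_{n\ge1}\pm\big(\{n\}\times S_n\big)
\]
is admissible. Dense sequences in the nonempty $F_k$, and hence labellings of $C$, can be chosen in a Borel way by the Kuratowski--Ryll-Nardzewski theorem.

Suppose that $t\oplus U$ carries the set associated to $(F_k)$ onto the set associated to $(F'_k)$. Outside $C_*$ the smallest positive first coordinate is $1$ in both sets, so $t=1$. The odd levels show that $U=u\otimes1$, and the even levels show that $F'_k=uF_k$ for all $k$. The converse is clear. \qed

\begin{theorem}\label{main}
Let $G$ be generated by a finite family $(g_i)_{i\in I}$, let $\omega$ be a normalized $3$-cocycle of $G$, and let $P=P^{\langle g_i:i\in I\rangle,\omega}$. Put $G_0=\langle g_i^{-1}g_j:i,j\in I\rangle$. If $G_0$ is amenable, then up to isomorphism exactly one hyperfinite subfactor has planar algebra $P$. If $G_0$ is not amenable, the following hold.

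{\rm(i)} For every Borel action of $\mathcal U(\ell^2)$ on a standard Borel space $\Omega$, there is a Borel family $(N_x\subset M_x)_{x\in\Omega}$ of hyperfinite subfactors with planar algebra $P$ such that points in the same orbit give isomorphic subfactors, and points in different orbits give subfactors which are not stably isomorphic.

{\rm(ii)} A subgroup of $\R_+$ is the relative fundamental group of a hyperfinite subfactor with planar algebra $P$ if and only if it is Polishable.
\end{theorem}

\pf The amenable case is known. Existence is \cite[Corollary 4.6]{BDG1}, and uniqueness is Popa's theorem (\cite{P1}, \cite{P2}; see \cite{Oc} for the corresponding statement on kernels).

Let $G_0$ be nonamenable. For an admissible set $C$, let $\cS(C)$ be the diagonal subfactor $R^1\subset M_I\otimes R^1$ defined by the $\alpha_{g_i}$. It is hyperfinite, and its planar algebra is $P$ by Lemma \ref{kernel} and \cite[Theorem 4.5]{BDG1}. Since every $\alpha_g$ fixes $p^t$, the amplification $\cS(C)^t$ is the diagonal subfactor $R^t\subset M_I\otimes R^t$.

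As a bimodule over $R^t$, the space $L^2(M_I\otimes R^t)$ is the direct sum of the irreducible bimodules $E_{i,j}\otimes L^2(R^t)$, which are those of the automorphisms $\alpha_{g_i}^{-1}\alpha_{g_j}$. So the subfactor determines the set of outer classes of these automorphisms, and hence the image of $G_0$ in $\Out R^t$. Theorem \ref{class} now gives
\begin{equation}\label{final}
\cS(C_1)\cong\cS(C_2)^t\iff C_2=(t\oplus U)C_1\ \text{ for some }U\in O(H).
\end{equation}

All the $\cS(C)$ act on one Hilbert space, and their canonical generators are Borel functions of the labels. So (i) follows from (\ref{final}) and Lemma \ref{univ}. By (\ref{final}) and Lemma \ref{polish}, every Polishable subgroup occurs in (ii).

For the converse we argue as in \cite[Proposition 2.1]{PV}. For any subfactor $N\subset M$, the automorphisms of $M\otimes B(\ell^2)$ which map $N\otimes B(\ell^2)$ onto itself form a Polish group. Its image under the continuous module homomorphism is $\cF(N\subset M)$. The quotient topology on this image is Polish and is finer than the topology of $\R_+$. \qed

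\begin{corollary}\label{all}
Suppose that $G_0$ is not amenable. There is a Borel map which assigns to every inclusion of von Neumann algebras on a separable Hilbert space a hyperfinite subfactor with planar algebra $P$, such that two inclusions are isomorphic if and only if the assigned subfactors are isomorphic.
\end{corollary}

\pf Faithful normal representations of infinite multiplicity on separable Hilbert spaces are unitarily equivalent. So two inclusions on $\ell^2$ are isomorphic if and only if their images under $x\mapsto x\otimes1$ are conjugate by a unitary of $\ell^2\otimes\ell^2$. Apply Theorem \ref{main}(i) to the conjugation action on pairs of von Neumann algebras on $\ell^2\otimes\ell^2$. \qed

\medskip
The diagonal subfactors are reducible, but Theorem \ref{class} also produces irreducible examples. Let $G$ be generated by subgroups $G_2$ and $G_3$ of orders $2$ and $3$. An outer action of $G$ on the hyperfinite II$_1$ factor $R$ gives an irreducible subfactor $R^{G_2}\subset R\rtimes G_3$ of index $6$ (\cite{BH}). Its planar algebra does not depend on the action (\cite{BDG2}). For $G=\Z/2*\Z/3$ this is the index $6$ planar algebra of \cite[Theorem A]{BV}.

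\begin{corollary}
If $G=\langle G_2,G_3\rangle$ is not amenable, then statements {\rm(i)} and {\rm(ii)} of Theorem \ref{main} hold for the planar algebra of $R^{G_2}\subset R\rtimes G_3$.
\end{corollary}

\pf As $G$ is infinite, $G_2\cap hG_2h^{-1}=\{e\}$ for $h\in G_3\setminus\{e\}$. So $L^2(R)u_h$ is an irreducible $R^{G_2}$-bimodule of dimension $2$ (\cite{BH}). A unitary normalizing $R^{G_2}$ spans a bimodule of dimension $1$, and therefore lies in $R$. Since $[R:R^{G_2}]=2$, these unitaries generate $R$. Thus the subfactor determines $R$. It also determines $G_2$, as the group of automorphisms of $R$ fixing $R^{G_2}$, and the image of $G_3$ in $\Out R$, through the normalizer of $R$ in $R\rtimes G_3$. Hence it determines the image of $G$ in $\Out R$.

Use the actions $\gamma$ of Remark \ref{action}, with $G_0=G$. The resulting subfactors satisfy (\ref{final}), and we conclude as before. \qed

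\begin{remark}
Theorem \ref{main} answers Popa's question for all diagonal planar algebras. It does not answer it for general nonamenable planar algebras. The construction in section \ref{kernels} uses a tensor product indexed by the group $G$, and we know no substitute for it when the bimodules of the subfactor do not come from a group.
\end{remark}

\end{document}
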